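# The column number of Δ-modular matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a rank-$r$ integer matrix whose maximal minors are at most $\Delta$ in absolute value has at most $\binom{r+1}2+20(\Delta-1)r$ nonzero columns up to sign. This establishes the conjectured order $\Theta(r^2+\Delta r)$ for all $\Delta$ and $r$. We also show that, for fixed $\Delta$ and large $r$, the maximum is exactly $\binom{r+1}2+c(\Delta)r+\mathrm{const}$. For all large $\Delta$, the coefficient $c(\Delta)$ is $\Delta$ if $4\mid\Delta$ and $\Delta-1$ otherwise.

## 1. Introduction

An integer matrix with $r$ rows and rank $r$ is *$\Delta$-modular* if all its $r\times r$ minors have absolute value at most $\Delta$. Let $g(\Delta,r)$ be the maximum number of nonzero columns, distinct up to sign, in such a matrix. Let $s(\Delta,r)\le g(\Delta,r)$ be the maximum number of nonzero, pairwise non-parallel columns. Determining these functions is the *column number problem* of integer programming.

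### Previous results

- Heller [H] proved $g(1,r)=\binom{r+1}2$.
- Lee, Paat, Stallknecht and Xu [LPSX] proved $\binom{r+1}2+(\Delta-1)r\le g(\Delta,r)\le\Delta^2\binom{r+1}2$, and conjectured that the lower bound is exact. Averkov and Schymura [AS] disproved this for $\Delta\in\{4,8,16\}$ and proved $g=O(\Delta r^4)$.
- The best bounds uniform in $\Delta$ have order $\Delta r^2$. Kroeker and Lund [KL] proved $g\le(2\Delta-1)\binom{r+1}2$. Pribytkova, Gribanov, Taletskii and Moiseev [PGTM] proved $g\le\Delta\binom{r+1}2$ when $r$ exceeds an absolute constant.
- For $r$ large in terms of $\Delta$, Paat, Stallknecht, Walsh and Xu [PSWX] proved $s\le\binom{r+1}2+80\Delta^7r$, improving on [GNW]. This was transferred to $g$ in [KL]. The linear coefficient was known only for $\Delta\le3$ [H, LPSX, OW, PWX].

The conjecture that $g(\Delta,r)=\Theta(r^2+\Delta r)$ arises from [LPSX, AS] and is recorded as open in [PGTM].

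### New results

**Theorem 1.** For all $\Delta,r\ge1$,
$$g(\Delta,r)\le\binom{r+1}2+20(\Delta-1)r .$$

This proves that conjecture, and is best possible apart from the constant 20.

A *$\Delta$-set* is a finite, affinely spanning set $K\subset\mathbb Z^n$, for any $n\ge0$, such that any $n$ vectors of $K-K$ have determinant at most $\Delta$ in absolute value. Put
$$\operatorname{ex}(K)=|K|-n-1,\qquad c(\Delta)=\sup\{\operatorname{ex}(K):K\text{ is a $\Delta$-set}\}.$$

**Theorem 2.** For every $\Delta$, the number $c(\Delta)$ is finite, and there are integers $b(\Delta),b'(\Delta)$ such that for all sufficiently large $r$,
$$s(\Delta,r)=\binom{r+1}2+c(\Delta)r+b(\Delta),\qquad g(\Delta,r)=\binom{r+1}2+c(\Delta)r+b'(\Delta).$$

**Theorem 3.** Let $c^*(\Delta)=\Delta$ if $4\mid\Delta$, and $c^*(\Delta)=\Delta-1$ otherwise. Then $c(1)=0$, and for $\Delta\ge2$,
$$c^*(\Delta)\le c(\Delta)\le\Delta-1+c(\lfloor\Delta/2\rfloor).$$
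Moreover, $c(\Delta)=c^*(\Delta)$ for $\Delta\le4$ and for all sufficiently large $\Delta$.

So the exact conjecture of [LPSX] fails for every multiple of 4, while its linear coefficient is correct for every other large $\Delta$. We do not determine the constant terms or the thresholds.

### Method

The starting point is the argument of Kung, Mayhew, Pivotto and Royle [KMPR] for binary matroids with no $AG(3,2)$-minor. They measure the loss on contracting $x$ by the lines through $x$. These lines become doubled points, and a circuit through too many doubled points lifts to a forbidden minor. Section 3 localizes this idea to rank five: either some contraction loses few points, or at most five contractions halve $\Delta$.

Section 2 shows that *every* contraction loses only $O(\Delta r)$ columns. It combines a width-averaging argument with the isotropic second-moment method of de Borbon and Panov [dBP] and of [KL]. The resulting inequality is an analogue of the heavy-cycle theorem of Bondy and Fan [BF]. Section 4 follows the spanning-clique strategy of [GN, PSWX, PWX].

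### Notation

For finite $S\subset\mathbb R^r$, let $\delta(S)$ be the largest absolute determinant of $r$ vectors of $S$, with $\delta=1$ if $r=0$. Adding points of $\operatorname{conv}(S\cup-S)$ does not change $\delta$.

A *$\Delta$-system* of rank $r$ is a finite set $A\subset\mathbb Z^r$ with $0\in A=-A$ and $1\le\delta(A)\le\Delta$. Put $m(A)=(|A|-1)/2$, and let $M(A)$ be the associated simple matroid. Thus $g$ and $s$ are the maxima of $m(A)$ and $|M(A)|$. Matroid terminology follows [O].

For a rational subspace $U$, let $A/U$ be the image of $A$ in the lattice $\mathbb Z^r/(U\cap\mathbb Z^r)$. We write $A/x$ for $A/\mathbb Rx$. The *index* of an independent set of lattice vectors is the index of the group it generates in the lattice of its span. If an independent subset of $A$ has index $i$ and span $U$, block expansion gives
$$\delta(A/U)\le\delta(A)/i. \tag{1}$$
In particular $i\le\Delta$, and both $A/U$ and $A\cap U$ are $\Delta$-systems.

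The *multiplicity* of $a\in\mathbb Z^n\setminus\{0\}$ is the greatest common divisor $k$ of its coordinates. Given $x=(a,t)\in\mathbb Z^n\times\mathbb R^j$, choose lattice coordinates with $a=ke_1$ and define
$$\pi_x(z,y)=(z_2,\dots,z_n,\;y-z_1t/k).$$
This projection along $x$ acts on each fibre $\{z\}\times\mathbb R^j$ by a translation. If $x\in\operatorname{conv}(S\cup -S)$, then
$$\delta(\pi_xS)\le\delta(S)/k. \tag{2}$$

## 2. Every contraction loses $O(\Delta r)$ columns

We need a standard form of radial isotropic position [B], and include a proof.

**Lemma 2.1.** Let $E\subset\mathbb R^n\setminus\{0\}$ be finite, with positive weights $w$ of total $W$. Suppose that $w(E\cap U)<W\dim U/n$ for every proper nonzero subspace $U$. Then, for some inner product,
$$\sum_{a,b\in E}w(a)w(b)\cos^2\angle(a,b)=W^2/n .$$

*Proof.* We minimize $f(Q)=\sum_a w(a)\log(a^TQa)$ over positive definite $Q$ of determinant 1.

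To see that the minimum exists, take a sequence with $\|Q\|\to\infty$ and eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Pass to a subsequence whose orthonormal eigenbases converge to $u_1,\dots,u_n$. Let $w_i$ be the total weight of those $a$ whose first nonzero coordinate in this basis is the $i$th. Then
$$f(Q)\ge\sum_iw_i\log\lambda_i-O(1)=\sum_{j<n}\Big(\sum_{i\le j}w_i-\frac{jW}n\Big)\log\frac{\lambda_j}{\lambda_{j+1}}-O(1).$$
Each bracket is positive by hypothesis, so $f(Q)\to\infty$.

Choose coordinates in which a minimizer is $I$. Stationarity gives $\sum_a w(a)aa^T/|a|^2=(W/n)I$. Now take squared Frobenius norms. ∎

**Lemma 2.2.** Let $S=-S\subset\mathbb Z^n\times\mathbb R$ be finite and spanning, with $\delta(S)\le D$. Let $w(z)$ be the length of the chord $\{y:(z,y)\in\operatorname{conv}S\}$. Then
$$W:=\sum_{z\in\mathbb Z^n\setminus\{0\}}w(z)\le4Dn .$$

*Proof.* We use induction on $n$, the case $n=0$ being trivial. For $n=1$, take $(q,y)\in S$ with $q$ maximal. Its determinants with the two ends of the chord over $z$ differ by $qw(z)$. Hence $w(z)\le2D/q$, and $W\le4D$.

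Let $n\ge2$, and suppose $W>4Dn$. Put $E=\{z\in\mathbb Z^n\setminus\{0\}:w(z)>0\}$.

Let $U$ be a proper subspace spanned by elements of $E$. The ends of the chords over $E\cap U$ span $U\times\mathbb R$. Their determinants relative to $(U\cap\mathbb Z^n)\times\mathbb R$ are at most $D$, because extending a basis by elements of $S$ multiplies its determinant by a nonzero integer. By induction, $w(E\cap U)\le4D\dim U$. So Lemma 2.1 applies, and we fix the resulting inner product.

*Projecting along the two ends of a chord.* Fix $a\in E$, of multiplicity $k$. Let $x^\pm$ be the ends of the chord over $a$. For a coset $C$ of $\mathbb Za$ not contained in $\mathbb Ra$, let $w^\pm(C)$ be the chord length of $\operatorname{conv}\pi_{x^\pm}S$ over the image of $C$. Each lattice line parallel to $a$ consists of $k$ cosets. So (2) and induction give
$$\sum_Cw^\pm(C)\le4D(n-1). \tag{3}$$

Chord length is concave on the projection of $\operatorname{conv}S$. Hence a nonempty $C\cap E$ is a progression $z_i=z_0+ia$, $0\le i\le\ell$. Write $[y^-(z),y^+(z)]$ for the chord over $z$. Then
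$$w^-(C)\ge y^+(z_\ell)-\ell y^-(a)-y^-(z_0),\qquad w^+(C)\ge y^+(z_0)-y^-(z_\ell)+\ell y^+(a).$$
Therefore
$$\frac{w^+(C)+w^-(C)}2\ge\frac{w(z_0)+w(z_\ell)+\ell w(a)}2=\sum_{i=0}^\ell w(z_i)-\frac12\sum_{i=1}^\ell\big(w(z_{i-1})+w(z_i)-w(a)\big).$$

Call $\{a,b,c\}\subset E$ a *triple* if $a+b+c=0$ and $a,b$ are independent. Summing over $C$, with $(b,c)=(z_{i-1},-z_i)$, and using (3), we get
$$4D(n-1)\ge W-\sum_{b\parallel a}w(b)-\frac12\sum_{(b,c):\,\{a,b,c\}\text{ a triple}}\big(w(b)+w(c)-w(a)\big).$$
Multiply by $w(a)$ and sum over $a\in E$:
$$4D(n-1)W\ge W^2-\sum_{(a,b):\,a\parallel b}w(a)w(b)-\sum_{\text{triples }T}H(T), \tag{4}$$
where
$$H(\{a,b,c\})=2\big(w(a)w(b)+w(b)w(c)+w(c)w(a)\big)-w(a)^2-w(b)^2-w(c)^2 .$$

*Bounding $H$.* Let $\alpha,\beta,\gamma$ be the angles opposite $a,b,c$ in the triangle with these side vectors. Take three planar unit vectors separated by the angles $2\alpha,2\beta,2\gamma$. Their combination with coefficients $w(a),w(b),w(c)$ has nonnegative squared length, which says that
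$$H(T)\le4\big(w(b)w(c)\cos^2\alpha+w(c)w(a)\cos^2\beta+w(a)w(b)\cos^2\gamma\big).$$
This holds for any three angles summing to $\pi$. If one angle is obtuse, we may decrease it to $\pi/2$ and increase the other two. So the term of an obtuse angle can be omitted. The remaining nonzero terms belong to pairs of vectors with negative inner product.

Each pair lies in at most one triple. Since $w(-b)=w(b)$, it follows that
$$\sum_TH(T)\le4\sum_{\substack{\{a,b\}:\ a\nparallel b\\ \langle a,b\rangle<0}}w(a)w(b)\cos^2\angle(a,b)=\sum_{(a,b):\,a\nparallel b}w(a)w(b)\cos^2\angle(a,b).$$
By Lemma 2.1, the right side of (4) is at least $W^2(1-1/n)$. Thus $W\le4Dn$, a contradiction. ∎

**Corollary 2.3.** If $A$ is a $\Delta$-system of rank $r$ and $0\ne x\in A$, then $|A|-|A/x|\le4\Delta r$. Equivalently, $m(A)-m(A/x)\le2\Delta r$.

*Proof.* Choose lattice coordinates with $x$ on the last axis. Then $|A|-|A/x|\le\sum_zw(z)$. The terms with $z\neq0$ sum to at most $4\Delta(r-1)$. Also $w(0)\le2\Delta$, since $(0,y)$ and suitable $r-1$ vectors of $A$ have absolute determinant at least $|y|$. ∎

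## 3. Doubled points and the proof of Theorem 1

**Lemma 3.1.** Let $M$ be a nonempty simple matroid in which every restriction of rank at most five is regular. If every element lies in at least $\tau$ triangles, then $|M|\ge\binom{\tau+2}2$.

*Proof.* Assume $\tau\ge1$. Every line has at most three points. Fix $x$, and let $N=\operatorname{si}(M/x)$. Let $P$ be the set of points of $N$ arising from triangles through $x$. Then
$$|P|\ge\tau,\qquad |M|=1+2|P|+|N\setminus P|.$$
Restrictions of $N$ of rank at most four are binary. The following is the analogue of [KMPR, Lemma 4.1].

$(*)$ *No circuit of $N$ with at most five elements contains three points of $P$.*

Indeed, contracting the other elements of such a circuit in $M$ makes three triangles through $x$ coplanar and keeps them distinct. This gives a seven-point plane as a minor of a restriction of rank at most five, contradicting regularity.

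Each $p\in P$ lies in at least $\tau-1$ triangles of $N$. To see this, take a preimage $a$ of $p$. The triangles through $a$ that avoid $x$ map to triangles through $p$. Their images are distinct, since otherwise $M$ has a seven-point plane.

For $y\in N\setminus P$, let $P(y)$ be the set of points of $P$ that lie in a triangle with $y$. Call $y$ *light* if $|P(y)|\le2$.

If $\{y,p,q\}$ is a triangle with $p,q\in P$, then $y\notin P$ by $(*)$, and $y$ is light. Otherwise a further triangle $\{y,u,y'\}$ with $u\in P$ would make $\{p,q,u,y'\}$ a circuit, contrary to $(*)$.

We claim that every triangle $\{p,y,z\}$ with $p\in P$ contains a light point. Suppose not. Then $y,z\notin P$, and we can choose $q\in P(y)\setminus\{p\}$ and $u\in P(z)\setminus\{p,q\}$. Let the corresponding triangles be $\{y,q,y'\}$ and $\{z,u,z'\}$. By the previous paragraph, $y',z'\notin P$.

All these points lie in the span of $p,y,q,u$. In a binary representation of that span,
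$$p+q+u+y'+z'=0 .$$
If $y'=z'$, then $\{p,q,u\}$ is a circuit. Otherwise we have five distinct nonzero binary vectors with sum zero, and these form a circuit. Both cases contradict $(*)$, proving the claim.

Distinct triangles through $p$ contain distinct light points. Hence
$$|P|(\tau-1)\le\sum_{y\text{ light}}|P(y)|\le2|N\setminus P| .$$
It follows that $|M|\ge1+2\tau+\binom\tau2=\binom{\tau+2}2$. ∎

**Proof of Theorem 1.** We use induction on $r$, simultaneously for all $\Delta$. Rank zero is trivial. Let $A$ be a $\Delta$-system of rank $r\ge1$, and put $q=20(\Delta-1)$.

Suppose that some independent set of at most five vectors of $A$ has index at least 2. Let $U$ be its span. By (1), $A/U$ is a $\lfloor\Delta/2\rfloor$-system. At most five applications of Corollary 2.3, followed by induction, give
$$m(A)\le10\Delta r+\binom{r+1}2+20\Big(\frac\Delta2-1\Big)r=\binom{r+1}2+qr .$$

Otherwise all nonzero vectors of $A$ are primitive, so $|M(A)|=m(A)$. Also, every restriction of $M(A)$ of rank at most five is regular. Choose $x$ lying in the minimum number $\tau$ of triangles. By Lemma 3.1 and induction,
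$$\binom{\tau+1}2\le m(A)-\tau-1=|M(A/x)|\le\binom r2+q(r-1)\le\binom{r+q}2 .$$
Thus $\tau+1\le r+q$, and
$$m(A)\le\binom r2+q(r-1)+r+q=\binom{r+1}2+qr.\qquad∎$$

## 4. Large rank: the proof of Theorem 2

In this section $\Delta$ is fixed and $c=c(\Delta)$. Implicit constants may depend on $\Delta$, and in Proposition 4.3 also on $\mu$.

### The lower bound

We use difference sets of pyramids, as in [LPSX, AS]. If $K\subset\mathbb Z^n$ is a $\Delta$-set, so is $(K\times\{0\})\cup\{e_{n+1}\}$. Indeed, in a determinant of differences, one column involving the apex can be used to eliminate the apex from all the others.

This operation preserves $\operatorname{ex}$ and adds $|K|=n+1+\operatorname{ex}(K)$ directions to the difference set. Since $K-K$ has at least $\binom{n+1}2$ directions,
$$s(\Delta,r)\ge\binom{r+1}2+\operatorname{ex}(K)(r-n)\qquad(r\ge n). \tag{5}$$
By Theorem 1, $c\le20(\Delta-1)$. In particular, the supremum defining $c$ is attained.

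### Local nullity

Let $x$ be an element of a simple matroid $M$. From each line $L$ through $x$, choose $|L|-2$ elements other than $x$. Let $\nu_M(x)$ be the nullity (size minus rank) of the chosen set in $M/x$. It is independent of the choices, and it cannot increase on passing to a restriction containing $x$. The loss on contracting $x$ is
$$\lambda_M(x):=|M|-|\operatorname{si}(M/x)|=1+\sum_{L\ni x}(|L|-2)\le r(M)+\nu_M(x). \tag{6}$$

**Lemma 4.1.** Let $M=M(A)$ for a $\Delta$-system $A$. If $\nu_M(x)>c$, then $\nu_{M|X}(x)>c$ for some set $X\ni x$ of size $O(1)$.

*Proof.* We first bound the size of circuits of $M/x$ inside the chosen set; compare the spike bound of [PSWX]. Such a circuit of size $k\ge3$ comes from $k$ distinct lines through $x$. Restrict to their span, and put $x$ on the last axis of $\mathbb Z^k$.

The $i$th line contains vectors $\alpha_i(z_i,\sigma_i)$ and $\alpha_i'(z_i,\sigma_i')$, where $z_i$ is primitive and $\sigma_i\ne\sigma_i'$. By (1) applied to $A/x$, we may take $\alpha_i,\alpha_i'\in\{1,\dots,\Delta\}$. Hence $|\sigma_i-\sigma_i'|\ge\Delta^{-2}$.

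The determinant of the vectors $(z_i,\sigma_i)$ is $\sum n_i\sigma_i$, where the $n_i$ are nonzero integers. It stays in $[-\Delta,\Delta]$ when any of the $\sigma_i$ are replaced by $\sigma_i'$. Thus $k\le2\Delta^3$.

Now take $c+1$ fundamental circuits in the chosen set, and let $X$ be the union of the lines through $x$ that meet them. Each line has size $O(1)$ by Theorem 1. ∎

The next lemma builds on the analysis of spanning cliques in [PSWX] and [PWX, §2.1].

**Lemma 4.2.** There is $\beta=\beta(\Delta)$ with the following property. Suppose that a $\Delta$-system $B$ of rank $\rho$ contains $V-V$, where $V\subset\mathbb Z^\rho$ consists of $\rho+1$ affinely independent points. Then at most $\beta$ elements $x$ of $M(B)$ have $\nu(x)>c$.

*Proof.* Write each $b\in B$ as $\sum_{v\in V}b_vv$ with $\sum b_v=0$. Let $D_0\le\Delta$ be the absolute determinant of a spanning tree of differences on $V$. For $\emptyset\ne S\subsetneq V$, take $b$ together with spanning trees on $S$ and $V\setminus S$. Their determinant shows that
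$$D_0\sum_{v\in S}b_v\in\mathbb Z\cap[-\Delta,\Delta]. \tag{7}$$
So $b$ has support of size at most $2\Delta$, and its coordinates take $O(1)$ possible values.

*Step 1: a bounded exceptional set.* Start with a singleton $V_0\subset V$, and write $U=\operatorname{span}(V_0-V_0)$. If some $b\in B$ is not in $V-V+U$, add its support to $V_0$. Let $U_1$ be the new span.

The part of $B/U$ in $U_1/U$ has a basis of index at least 2. Otherwise (7), applied to this part with $\Delta=1$, would force $b\in V-V+U$. So each enlargement at least halves $\delta(B/U)$.

After at most $\log_2\Delta$ enlargements, every $b\in B$ has the form $v-v'+y$ with $v,v'\in V$ and $y\in U\cap\mathbb Z^\rho$. There are $O(1)$ possible values of $y$.

Fix $y\ne0$. There cannot be $\Delta+1$ disjoint pairs $\{v_i,v_i'\}\subset V\setminus V_0$ with $v_i-v_i'+y\in B$. If there were, these vectors and the vectors $v_i'-v_{i+1}$, with indices taken cyclically, would be independent and would sum to $(\Delta+1)y$. Their index would then be at least $\Delta+1$.

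For each $y\neq0$, add to $V_0$ the points of a maximal family of such disjoint pairs. We still have $|V_0|=O(1)$. For $v\notin V_0$, put
$$K_v=\{p\in\operatorname{aff}V_0:v-p\in B\}\supseteq V_0 .$$
The elements of $B$ with nonzero $v$-coordinate are now exactly
$$\pm(v-p),\qquad p\in K_v\cup\big(V\setminus(V_0\cup\{v\})\big). \tag{8}$$

*Step 2: typical points.* There are $O(1)$ possible sets $K_v$. Call $v\notin V_0$ *typical* if at least $|V_0|$ points $v'\notin V_0$ have $K_{v'}=K_v$. All but $O(1)$ points of $V$ are typical.

If $v$ is typical, then $K_v$ is a $\Delta$-set in the lattice of its affine span. Indeed, take $|V_0|-1$ independent differences $p_i-q_i$ of $K_v$, and distinct points $v_i$ with $K_{v_i}=K_v$. The vectors $v_i-p_i,\ v_i-q_i$ of $B$ are independent, and their index is a multiple of the index of the $p_i-q_i$.

Thus $|K_v|\le|V_0|+c$. So (8) describes a spanning cocircuit $C^*$ of $M(B)$ with at most $\rho+c$ elements.

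Let $x\in C^*$. Every line through $x$ has at most one point outside $C^*$. The set defining $\nu(x)$ can therefore be chosen inside $C^*\setminus\{x\}$, which has nullity at most $c$ in $M(B)/x$. Hence $\nu(x)\le c$.

Finally, only $O(1)$ elements of $B$ have no typical point in their support. ∎

**Proposition 4.3.** Fix $\mu$. For sufficiently large $r$, no $\Delta$-system $A$ of rank $r$, with $M=M(A)$, satisfies all of the following:

1. $|M|\ge\binom{r+1}2-\mu$;
2. $\lambda_M(x)\ge r-\mu$ for all $x$;
3. $\lambda_M(x)>r+c$ for all but at most $\mu$ elements $x$.

*Proof.* Suppose that $A$ does. By (6) and Lemma 4.1, there is a set $X$ of rank $k=O(1)$ containing $\beta+1$ elements $x$ with $\nu_{M|X}(x)>c$. We construct a quotient of $A$ that preserves $M|X$ and satisfies the hypothesis of Lemma 4.2. This will be a contradiction. Put $t=2k+1$.

*Step 1: there are independent $u_1,\dots,u_t,v_1,\dots,v_t\in A$ with all $u_i-v_j\in A$.*

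By repeated use of (1), there is a subspace $F$, spanned by at most $2\log_2\Delta$ vectors of $A$, such that all independent sets of size at most two in $A/F$ have index 1. Define a graph on $A\setminus F$ by joining $a$ and $b$ if they are independent modulo $F$ and $a-b\in A$.

Fix $a\in A\setminus F$. The lines of $M$ through $a$ inside $F+\mathbb Ra$ contribute $O(1)$ to $\lambda_M(a)$. The span of any other line through $a$ meets $F$ trivially, so all its independent pairs from $A$ have index 1. Such a line has at most three points, and if it has three, it supplies two neighbours of $a$. By (2) of the hypothesis, all degrees are at least $2r-O(1)\ge r$. They are at most $|A\cap(A+a)|\le|A|-|A/a|\le4\Delta r$, by Corollary 2.3.

The map $b\mapsto a-b$ is an involution on the neighbours of $a$. Hence the random-walk matrix $R$ satisfies $R\phi=\phi/2$ for every linear functional $\phi$. So $1/2$ is an eigenvalue of multiplicity at least $r-\dim F\ge r/2$. All eigenvalues of $R$ are real, so $\operatorname{tr}R^4\ge r/32$.

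There are therefore at least $r^5/32$ closed walks of length four. Let $d(a,b)$ be the number of common neighbours of $a$ and $b$. Since $|A|=O(r^2)$, some $a$ satisfies $\sum_bd(a,b)^2=\Omega(r^3)$. On the other hand, $\sum_bd(a,b)=O(r^2)$ and $d(a,b)=O(r)$. It follows that $\Omega(r)$ vertices $b$ have $d(a,b)=\Omega(r)$.

For any fixed $n$, averaging over the $n$-subsets of the neighbourhood of $a$ now gives a $K_{n,n}$. A subspace spanned by $2t$ vectors of $A$ contains $O(1)$ vectors of $A$. So, if $n$ is a large enough constant, we can choose the $u_i$ and $v_j$ greedily from the two sides.

Let $Q$ be the set of all $u_i$, $v_j$ and $u_i-v_j$.

*Step 2: making $Q$ spanning.* We claim that
$$r_M(Y)+r_M(Z)\ge r+k$$
whenever $Y\supseteq X$, $Z\supseteq Q$ and $Y\cup Z=E(M)$.

Suppose not, and assume that $Y,Z$ are flats. Both have rank at least $k$, so both are proper. Let $j\le(r+k)/2$ be the smaller rank. Theorem 1 gives
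$$|M|\le\binom{j+1}2+\binom{r+k-j+1}2+O(r)=\binom{r+1}2-j(r+k-j)+O(r).$$
By the first hypothesis, $j=O(1)$. So the smaller flat has $O(1)$ elements. Take $x$ outside the larger flat. Every line through $x$ has at most one point in that flat, so $\lambda_M(x)=O(1)$. This contradicts the second hypothesis and proves the claim.

Edmonds' matroid intersection theorem [O] says that a largest common independent set of two matroids on $E$ has size $\min_Y\big(r_1(Y)+r_2(E\setminus Y)\big)$. Apply it to
$$r_1(Y)=r_M(Y\cup X)-k,\qquad r_2(Y)=r_M(Y\cup Q)-2t .$$
By the claim, there is a common independent set of size $r-2t$. Take the quotient of $A$ by its span. The quotient map is injective on the spans of $X$ and of $Q$, and $Q$ becomes spanning.

*Step 3: completing the clique.* The set $V=\{0,u_1,\dots,u_t,v_1,\dots,v_t\}$ is now an affine basis. Call two of its points adjacent if their difference is in the current system. Contracting such a difference identifies the two points and leaves an affine basis. It preserves $M|X$ provided the difference is outside the current span of $X$.

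Consider the vectors $u_i-v_i$ in turn, and contract each one that is outside the current span of $X$. At least $t-k=k+1$ are contracted. The resulting merged points are adjacent to all other points.

If some point is not adjacent to all others, its differences with $k+1$ of the merged points are independent. One of these differences is outside the span of $X$, and we contract it. Repeating this makes all pairs adjacent, giving the required quotient. ∎

**Proof of Theorem 2.** Let $f$ be $s(\Delta,\cdot)$ or $g(\Delta,\cdot)$. We show that
$$f(r)\le f(r-1)+r+c\quad\text{for all large }r. \tag{9}$$
Given this, the integer sequence $f(r)-\binom{r+1}2-cr$ is eventually non-increasing. It is bounded below by (5), so it is eventually constant.

For $f=s$, an extremal system violating (9) contradicts Proposition 4.3 with $\mu=0$.

For $f=g$, let $A$ be an extremal system violating (9). Then $m(A)-m(A/x)>r+c$ for all nonzero $x\in A$. Let $U$ be the span of the non-primitive vectors of $A$. By (1), $\dim U\le\log_2\Delta$. So $m(A\cap U)\le\mu$ for a constant $\mu$.

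Put $\theta(A)=m(A)-|M(A)|$. Then $\theta(A)=\theta(A\cap U)\le\mu$, and
$$\lambda_{M(A)}(x)=m(A)-m(A/x)-\theta(A)+\theta(A/x).$$
If $x\notin U$, then $A\cap U$ embeds linearly in $A/x$, so $\theta(A/x)\ge\theta(A)$. All three conditions of Proposition 4.3 follow, a contradiction. ∎

## 5. The linear coefficient: the proof of Theorem 3

Let $J\subset\mathbb Z^n$ be finite and affinely spanning, with $n\ge1$. An *extreme difference* of $J$ is a vertex $a$ of $\operatorname{conv}(J-J)$. It has a unique expression $a=u-v$ with $u,v\in J$, since a functional exposing $a$ has a unique maximizer and a unique minimizer on $J$.

Let $k$ be the multiplicity of $a$. Two points of $J$ on a line parallel to $a$ are at most $k$ lattice steps apart, with equality only for $u,v$. So the line $uv$ contains at most $k+1$ points of $J$, and every other parallel line contains at most $k$. In particular,
$$k=1\quad\Longrightarrow\quad\operatorname{ex}(J/a)=\operatorname{ex}(J). \tag{10}$$

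**Lemma 5.1.** Give $J$ nonnegative weights $w$ of total $W>0$. Some extreme difference $a$, of multiplicity $k$, satisfies
$$\sum_{\ell}\ \max_{z\in J\cap\ell}w(z)\ge(1-2k^2/n)W,$$
where $\ell$ runs over the lines parallel to $a$ that meet $J$.

*Proof.* Use the inner product whose unit ball is the minimum-volume ellipsoid containing $J-J$. By John's theorem [J], there are unit vectors $a_i\in J-J$ and $\lambda_i>0$ with $\sum\lambda_ia_ia_i^T=I$ and $\sum\lambda_i=n$. Each $a_i$ is an extreme difference.

Choose $z,z'\in J$ independently, with probabilities proportional to $w$. Since $\mathbb E|z-z'|^2\le1$, some $a=a_i$ has $\operatorname{Var}\langle z,a\rangle\le1/(2n)$. On each line parallel to $a$, at most one lattice point has $\langle z,a\rangle$ at distance less than $1/(2k)$ from the mean. By Chebyshev's inequality, all other points have total weight at most $2k^2W/n$. ∎

Now let $K\subset\mathbb Z^n\times\mathbb R^j$ be finite and affinely spanning. Write $J$ for its projection to $\mathbb Z^n$, write $K_z$ for its fibre over $z$, and put $D=\delta(K-K)$.

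**Lemma 5.2.** The sum $\sum_{z\in J}\operatorname{vol}_j(\operatorname{conv}K_z)$ is at most $D$ if $j=1$, and at most $\pi D/4$ if $j=2$.

*Proof.* Let $n=0$. The case $j=1$ is trivial. For $j=2$, Sas's theorem [S] says that a planar convex body contains a convex quadrilateral with at least $2/\pi$ of its area. The area of this quadrilateral is half the absolute determinant of its diagonals, so it is at most $D/2$.

For $n\ge1$, take an extreme difference $a=u-v$ of multiplicity $k$. Let $x$ be a point of $K$ over $u$ with largest last coordinate, minus a point over $v$ with smallest last coordinate. Under $\pi_x$, the fibres over $u$ and $v$ land on opposite sides of a hyperplane of $\mathbb R^j$. So the new fibre belonging to the line $uv$ has volume at least the sum of their volumes.

Each new fibre also has volume at least that of every fibre mapped into it. Counting $u,v$ together, each line contributes at most $k$ terms. So the old sum is at most $k$ times the new sum. Apply (2) and induction. ∎

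From now on $j=1$. Let $w(z)$ be the length of the interval $\operatorname{conv}K_z$, and put $W=W(K)=\sum_z w(z)$. The proof above works both for $x^+$ (top over $u$ minus bottom over $v$) and for $x^-$ (bottom over $u$ minus top over $v$). It gives
$$W\le kW(\pi_{x^\pm}K)\le D. \tag{11}$$

**Lemma 5.3.** If $W=D$, then $\operatorname{ex}(J)\le1$. If in addition $\operatorname{ex}(J)=1$ and $K\subset\mathbb Z^{n+1}$, then $4\mid D$.

*Proof.* We use induction on $|J|$. The case $n=0$ is trivial. If some extreme difference is primitive, pass to $\pi_{x^+}K$. By (2), (10), (11) and Lemma 5.2, this preserves $W$, $D$ and $\operatorname{ex}(J)$. It also preserves integrality.

So assume that every extreme difference $a=u-v$ has multiplicity $k\ge2$. Equality holds in (11) line by line. For both projections $\pi_{x^\pm}$, this has the following consequences.

- **(a)** A line parallel to $a$, other than $uv$, with positive total width contains exactly $k$ points of $J$. Their intervals all have the same image.
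- **(b)** The new width for the line $uv$ is $w(u)+w(v)$. If it is positive, all $k-1$ intermediate lattice points belong to $J$. The image of each of their intervals is the union of the images of the two end intervals.

Suppose $n=1$. After a shear and a translation, $v=0$, $u=k$, and the end intervals are $[0,p]$ and $[0,q]$ respectively. Here $p+q>0$, since $W>0$. Applying (b) to $x^+=(k,q)$ and $x^-=(k,-p)$ shows that the interval over $i$ has lower end
$$-q+iq/k=-ip/k\qquad(0<i<k).$$
This forces $k=2$ and $p=q>0$. So $J$ has three points, with widths $p,2p,p$, and $D=4p$. Both assertions follow.

Suppose $n\ge2$, and let $S=\{z:w(z)>0\}$. By (a) and (b), a line parallel to an extreme difference that meets $S$ meets it at least twice. There are $n$ independent extreme differences, so $S$ is affinely spanning. Slicing in these directions and using induction on their number also gives $|S|\ge2^n$.

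Fix an extreme difference $u-v$. Since $S$ is not collinear, there is a line as in (a). Its intervals coincide under both projections, so $x^+=x^-$. This means $w(u)=w(v)=0$, and so $S\ne J$.

By Lemma 5.2, the part of $K$ over $S$ also attains equality. Induction gives $2^n-n-1\le\operatorname{ex}(S)\le1$, so $n=2$.

Now $\pi_{x^+}K$ attains equality and has a one-dimensional base. It has at least two fibres of positive width and, by (b), a fibre of width zero. This contradicts the description for $n=1$. ∎

**Lemma 5.4.** There is an absolute constant $\eta>0$ such that $\operatorname{ex}(J)\ge2$ implies $W\le(1-\eta)D$.

*Proof.* Projecting along a primitive extreme difference, as in (11), preserves $\operatorname{ex}(J)$ and does not decrease $W/D$. So we may assume that no extreme difference is primitive, and that $W>0.9D$.

*Every nonzero $a\in J-J$ has multiplicity $k\le8$.* Put $a$ on the last lattice axis, and regard $K$ as a subset of $\mathbb Z^{n-1}\times\mathbb R^2$. In the convex hull of a planar fibre, the vertical chord length is concave. So its sum over integer abscissae is at most the area plus the longest vertical chord. That chord is no longer than the corresponding interval of $\pi_xK$, where $x\in K-K$ lies over $a$. Lemma 5.2 and (2) give
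$$W\le(\pi/4+1/k)D .$$
For $k\ge9$, this is less than $0.9D$.

*There are finitely many possible bases $J$.* The points of $J$ are distinct modulo 9, so $|J|\le9^n$. Lemma 5.1 and (11) give $(1-128/n)W\le D/2$, so $n<288$.

For each $z$ we have $w(z)\,\delta(J-J)\le D$. Summing over $z$ gives $\delta(J-J)\le|J|/0.9$.

Translate $J$ to contain 0, and put a maximum-determinant basis from $J-J$ in Hermite normal form. There are finitely many such forms. By Cramer's rule, all points of $J$ have coordinates in $[-1,1]$ with respect to this basis. So only finitely many $J$ occur, up to affine lattice automorphisms.

*Compactness.* If the lemma fails, there is a sequence of sets $K$ with the same base $J$ and with $W/D\to1$. Keep only the ends of each fibre, and scale the last coordinate so that $D=1$. Subtract an affine function so that the bottom points over a fixed affine basis in $J$ have height zero. The determinant bound then puts all heights in $[-1,1]$. A subsequence converges to a set with base $J$ and $W=D=1$, contradicting Lemma 5.3. ∎

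**Proof of Theorem 3.** The set $\{0,\dots,\Delta\}$ shows that $c(\Delta)\ge\Delta-1$. If $4\mid\Delta$, then
$$\{0,1\}^2\times\{0,\dots,\Delta/4\}$$
is a $\Delta$-set, since a $3\times3$ matrix with entries in $[-1,1]$ has determinant at most 4. It has $\operatorname{ex}=\Delta$. Thus $c\ge c^*$. The bound $c(\Delta)\le20(\Delta-1)$ gives $c(1)=0$.

Let $\Delta\ge2$. Choose a $\Delta$-set $K\subset\mathbb Z^N$ with $\operatorname{ex}(K)=c(\Delta)$ and $N$ minimal. By (10), none of its extreme differences is primitive.

Given a nonzero $a\in K-K$ of multiplicity $k$, put $a$ on the last axis. The base $J=K/a$ is a $\lfloor\Delta/k\rfloor$-set, and $|K|\le|J|+W$. By Lemma 5.2,
$$c(\Delta)\le W-1+\operatorname{ex}(J),\qquad W\le D\le\Delta. \tag{12}$$
Taking $a$ extreme gives $c(\Delta)\le\Delta-1+c(\lfloor\Delta/2\rfloor)$. It follows that $c(\Delta)\le2\Delta$ for all $\Delta$, and that $c=c^*$ for $\Delta\le4$.

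Now fix an integer $T\ge2/\eta$, and let $\Delta$ be large.

*Case 1: some difference has multiplicity at least $T$.* Use it in (12). Then $\operatorname{ex}(J)\le2\Delta/T\le\eta\Delta$. If $\operatorname{ex}(J)\ge2$, Lemma 5.4 gives $c(\Delta)\le\Delta-1$. Otherwise $c(\Delta)\le\Delta$. Equality requires $W=D=\Delta$ and $\operatorname{ex}(J)=1$, and then $4\mid\Delta$ by Lemma 5.3. So $c(\Delta)\le c^*(\Delta)$.

*Case 2: all multiplicities are less than $T$.* The points of $K$ are distinct modulo $T$, so $\Delta\le|K|\le T^N$. Hence $N\ge10T^2$ when $\Delta$ is large. Lemma 5.1, applied to $K$ with unit weights, gives an extreme difference $a$ with
$$|K|-|K/a|\le\frac{2T^2}N\big(c(\Delta)+N+1\big)\le\frac{c(\Delta)}5+4T^2 .$$
Since $a$ is not primitive, $\operatorname{ex}(K/a)\le c(\lfloor\Delta/2\rfloor)$. Thus $c(\Delta)\le\frac54c(\lfloor\Delta/2\rfloor)+5T^2$.

We have shown that, for all large $\Delta$,
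$$c(\Delta)\le\max\Big\{c^*(\Delta),\ \tfrac54c(\lfloor\Delta/2\rfloor)+5T^2\Big\}.$$
The finite number $L=\limsup c(\Delta)/\Delta$ therefore satisfies $L\le\max\{1,5L/8\}$, so $L\le1$. The second term in the maximum is then eventually less than $\Delta-1$. Hence $c(\Delta)=c^*(\Delta)$ for all large $\Delta$. ∎

**Remark.** The equality $c=c^*$ does not hold for every $\Delta$; compare the examples in [AS]. Let $K=V-V$, where $V=\{0,e_1,e_2,e_3\}$. Then $|K|=13$ and $\delta(K)=1$. Since $K-K\subset2\operatorname{conv}K$, the set $K$ is an 8-set, and so $c(8)\ge9$.
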